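\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sfG}{\mathsf{G}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inte}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Roe $C^*$-algebras and exactness]{Roe $C^*$-algebras and exactness for locally compact groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a second countable, locally compact, Hausdorff groupoid with a Haar system is exact in the sense of Kirchberg and Wassermann if and only if it is amenable at infinity. For an \'etale groupoid both conditions are equivalent to exactness of the reduced $C^*$-algebra, which removes the inner amenability hypothesis from a theorem of Anantharaman-Delaroche. The proof uses a coarse structure on a groupoid with non-compact unit space, and a comparison between a scalar operator and its twist by a matrix algebra. As an application, we characterize the foliations with Hausdorff holonomy groupoid whose $C^*$-algebra is exact.
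\end{abstract}

\maketitle

\section{Introduction}

This article concerns exactness of locally compact groupoids, which we approach through the coarse geometry of their fibres. For a countable discrete group $\Gamma$ the picture is complete, by work of Kirchberg--Wassermann \cite{KW}, Higson--Roe \cite{HR}, Guentner--Kaminker \cite{GK} and Ozawa \cite{Oz}. The algebra $C^*_r(\Gamma)$ is exact if and only if the reduced crossed product by $\Gamma$ preserves short exact sequences, if and only if $\Gamma$ acts amenably on a compact space, if and only if $\Gamma$ has Yu's property A.

Anantharaman-Delaroche \cite{AD} developed these notions for a groupoid $\sfG$ and established the implications
\[
\begin{array}{c}\text{strongly amenable}\\ \text{at infinity}\end{array}
\Longrightarrow
\begin{array}{c}\text{amenable}\\ \text{at infinity}\end{array}
\Longrightarrow\ \text{KW-exact}\ \Longrightarrow\ C^*_r(\sfG)\text{ is exact}.
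\]
She reversed all three arrows for \'etale groupoids that are \emph{inner amenable}, a class containing the transformation groupoids of discrete groups, and left open whether they can be reversed without this hypothesis. The middle arrow was reversed for locally compact groups by Brodzki, Cave and Li \cite{BCL}. For a metric space of bounded geometry, Sako \cite{Sa2} showed that exactness of the uniform Roe algebra implies property A. We know of no earlier result that covers all \'etale groupoids.

Two examples show why one would like to drop the hypothesis. The first is the holonomy groupoid of a foliation, restricted to a transversal. It is generated by local diffeomorphisms and need not come from a group action. Here one wants to know what exactness of the foliation $C^*$-algebra says about the leaves.

The second is the Weyl groupoid of a Cartan subalgebra \cite{Re}. Here the $C^*$-algebra is given first, and exactness may be all that one knows about it.\\

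Our setting resembles that of Tang, Willett and Yao \cite{TWY}. To study foliations, they pass to an auxiliary groupoid whose unit space is not compact, equip it with a coarse structure, and work in its Roe $C^*$-algebra. We consider the groupoid $\sfP$ of pairs of arrows of $\sfG$ that have the same range. Its unit space is all of $\sfG$, and its coarse structure records the large scale geometry of all fibres of $\sfG$ at once. We show that exactness is a property of this coarse structure.

\begin{thm}[Theorem \ref{thm:general}]
For a second countable, locally compact, Hausdorff groupoid $\sfG$ with a Haar system, the following are equivalent: $\sfG$ is strongly amenable at infinity; $\sfG$ is amenable at infinity; $\sfG$ is KW-exact; the fibres of $\sfG$ have property A uniformly.
\end{thm}

\begin{thm}[Theorem \ref{thm:etale}]
If $\sfG$ is in addition \'etale, these conditions hold if and only if $C^*_r(\sfG)$ is exact. They also hold if and only if the twisted algebra $C^*_r(\sfG,\Sigma)$ is exact for some twist $\Sigma$, and then it is exact for every twist.
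\end{thm}

Ozawa's argument for groups evaluates a finite rank approximation on the unitaries attached to group elements. A groupoid $C^*$-algebra has in general no element attached to a single arrow, and inner amenability serves as a substitute. We avoid the difficulty by using only finitely many elements of the algebra. Exactness provides, on every finite piece of every fibre, a matrix-valued connection whose rank does not depend on the piece. As in the Bochner--Lichnerowicz method, we then compare the twisted operator with a scalar one. The comparison loses a factor that depends only on the rank, and this factor becomes negligible for high powers of the operator. A second step passes from estimates on individual fibres to kernels that are continuous on $\sfP$.

Among the consequences, an \'etale groupoid with exact reduced $C^*$-algebra is inner exact, is amenable as soon as its full and reduced $C^*$-algebras agree, and has injective Baum--Connes assembly map (Corollary \ref{cor:etale}). For groupoids that are not \'etale we do not decide whether exactness of $C^*_r(\sfG)$ alone suffices. For locally compact groups that is a separate question, going back to \cite{KW}.\\

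Section \ref{sec:coarse} introduces the coarse structure on $\sfP$ and shows that property A of the fibres can be witnessed continuously. Section \ref{sec:roe} recalls the Roe algebra and deduces strong amenability at infinity from property A. Section \ref{sec:exact} contains the comparison estimate and the proofs of the two theorems. Section \ref{sec:app} gives the applications, and an appendix supplies a routine lemma on spaces of measures.

\section{Coarse structure on the fibres of a groupoid}\label{sec:coarse}

Throughout, $\sfG$ is a second countable, locally compact, Hausdorff groupoid with unit space $\sfG_0$ and range and source maps $r,s$. The product $gh$ is defined when $s(g)=r(h)$, and $AB$ denotes the set of all products of an element of $A$ with an element of $B$. We fix a left Haar system $\{\lambda^x\}$ on the fibres $\sfG^x:=r^{-1}(x)$. In particular $r$ and $s$ are open, and $\sup_x\lambda^x(B)<\infty$ for compact $B$. When $\sfG$ is \'etale we use counting measures. For $K\subseteq\sfG$ we put $K_0:=r(K)\cup s(K)$.

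\subsection{Tubes and property A}

Let
\[
\sfP:=\{(g,h)\in\sfG\times\sfG\mid r(g)=r(h)\},\qquad T_K:=\{(g,h)\in\sfP\mid g^{-1}h\in K\}.
\]
With the product $(g,h)(h,k)=(g,k)$, the closed set $\sfP$ is a groupoid with unit space $\sfG$. We call $T_K$ a \emph{tube} when $K$ is relatively compact. Note that $(g,h)\in T_K$ forces $s(g),s(h)\in K_0$.

We have $T_K^{-1}=T_{K^{-1}}$ and $T_KT_L\subseteq T_{KL}$, and if $(g,h)\in T_K$ with $g\in B$ then $h\in BK$. So the tubes $T_K$ with $K$ open form a coarse structure $\cale$ on $\sfP$ in the sense of \cite{HPR,TWY}. The measures $\lambda^x$ give a Haar system on $\sfP$. It has bounded geometry in the sense of \cite{TWY}, because $\lambda^{r(g)}(gK)=\lambda^{s(g)}(K)$.

\begin{defn}
Let $(\psi_j)$ be a family of non-negative functions on a subset $D$ of $\sfG$.
\begin{enumerate}
\item It is \emph{$L$-bounded} if $g^{-1}h\in L$ whenever $g,h\in D$ lie in the same fibre and $\psi_j(g)\psi_j(h)\neq0$ for some $j$.
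\item It is \emph{$(K,\eps)$-slow on $Y\subseteq D$} if $\sum_j\psi_j=1$ on $Y$ and
\[
\sum_j|\psi_j(g)-\psi_j(h)|\leq\eps\qquad\text{for all }(g,h)\in T_K\cap(Y\times Y).
\]
\end{enumerate}
\end{defn}

\begin{defn}\label{def:A}
The fibres of $\sfG$ have \emph{property A uniformly} if for every compact $K\subseteq\sfG$ and every $\eps>0$ there is a compact $L\subseteq \sfG$ with the following property. For every $x\in\sfG_0$, each finite set $F\subseteq\sfG^x\cap s^{-1}(K_0)$ carries a finite $L$-bounded family that is $(K,\eps)$-slow on $F$.
\end{defn}

The definition involves one finite subset of one fibre at a time, and asks for no continuity in $x$. For a discrete group it is a standard form of property A.

\begin{ex}\label{ex:fol}
Let $\sfG$ be the holonomy groupoid of a foliated closed Riemannian manifold, and assume that it is Hausdorff. The fibres are the holonomy covers of the leaves. The sets of arrows of length less than $R$ are open and relatively compact, and they exhaust $\sfG$; see \cite[Section 2]{TWY}. So Definition \ref{def:A} says the following. For all $R,\eps>0$ there is $S>0$ such that every finite subset of every holonomy cover has a partition of unity whose supports have diameter at most $S$, and which varies by at most $\eps$ in $\ell^1$ between points at distance at most $R$.
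\end{ex}

\subsection{Continuous partitions of unity}

We first treat compact subsets of $\sfG$. On these one can glue with a partition of unity on $\sfG_0$, which costs nothing because it is constant along the fibres.

\begin{lem}\label{lem:compact}
Assume that the fibres of $\sfG$ have property A uniformly, and let $K$ be compact and $\eps>0$. There is a compact $L$ such that for every compact $Y\subseteq s^{-1}(K_0)$ there is a finite $L$-bounded family $(\psi_j)$ in $C_c(\sfG)$ that satisfies $\sum_j\psi_j\leq1$ and is $(K,\eps)$-slow on $Y$.
\end{lem}

\begin{proof}
Let $U=U^{-1}$ be a compact neighbourhood of $K_0$ in $\sfG$, and put $K':=UKU\supseteq K$. Let $L'$ be given by Definition \ref{def:A} for $K'$ and $\eps$, and let $L$ be a compact neighbourhood of $UL'U$.

Fix $Y$ and $x\in r(Y)$. For $p\in Y\cap\sfG^x$ the set $pU$ is a compact neighbourhood of $p$ in $\sfG^x$. Hence $Y\cap\sfG^x\subseteq\bigcup_{p\in F}pU$ for some finite $F\subseteq Y\cap\sfG^x$. Let $(\psi^F_j)$ be an $L'$-bounded family that is $(K',\eps)$-slow on $F$.

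Let $p,q\in F$. If $p^{-1}q\notin K'$, the compact set $pU\times qU$ misses the closed set $T_K$. If $p^{-1}q\in L'$, it misses the closed set $\sfP\setminus T_{\inte L}$. As $F$ is finite, there are open subsets $O_p\supseteq pU$ of $\sfG$ such that
\begin{align}
p^{-1}q\notin K'&\ \Longrightarrow\ (O_p\times O_q)\cap T_K=\varnothing,\label{eq:far}\\
p^{-1}q\in L'&\ \Longrightarrow\ (O_p\times O_q)\cap\sfP\subseteq T_L.\label{eq:near}
\end{align}
The compact set $r(Y\setminus\bigcup_pO_p)$ does not contain $x$. Choose an open neighbourhood $W_x$ of $x$ in $\sfG_0$ whose closure misses this set. Then choose non-negative $\chi_p\in C_c(O_p)$ with $\sum_p\chi_p\leq1$, with equality on $Y\cap r^{-1}(\overline{W_x})$, and put
\[
\psi^x_j:=\sum_{p\in F}\psi^F_j(p)\chi_p .
\]
This family is $L$-bounded by \eqref{eq:near}, and its sum is $\sum_p\chi_p$. If $g,h\in Y\cap r^{-1}(W_x)$ and $(g,h)\in T_K$, then \eqref{eq:far} gives
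\[
\sum_j|\psi^x_j(g)-\psi^x_j(h)|\leq\sum_{p,q}\chi_p(g)\chi_q(h)\sum_j|\psi^F_j(p)-\psi^F_j(q)|\leq\eps .
\]

Finally, cover $r(Y)$ by finitely many of the $W_x$. Choose non-negative $\omega_x\in C_c(W_x)$ whose sum is at most $1$ and equals $1$ on $r(Y)$. The family $\big((\omega_x\circ r)\psi^x_j\big)_{x,j}$ has the required properties, since $r(g)=r(h)$ for $(g,h)\in T_K$.
\end{proof}

\begin{lem}\label{lem:slow}
For every compact $K$ and $\eps>0$ there is a locally finite family $(\eta_n)$ in $C_c(\sfG)$ that is $(K,\eps)$-slow on $\sfG$.
\end{lem}

\begin{proof}
Exhaust $\sfG$ by compact sets $B_1,B_2,\dots$ with $B_n\cup B_n(K\cup K^{-1})\subseteq\inte B_{n+1}$. Let $b_n:\sfG\to[0,1]$ be continuous, equal to $1$ on $B_n$ and to $0$ outside $B_{n+1}$. Put $\ell:=\sum_n(1-b_n)$. This function is continuous, vanishes on $B_1$, and takes values in $[n-1,n]$ on $B_{n+1}\setminus B_n$. So it is proper, and $|\ell(g)-\ell(h)|\leq2$ on $T_K$. Take $\eta_n:=\max\{0,1-|\eps\ell/4-n|\}$ for $n\geq0$.
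\end{proof}

\begin{prop}\label{prop:kernel}
Assume that the fibres of $\sfG$ have property A uniformly. For every compact $K$ and $\eps>0$ there is a continuous function $k:\sfP\to[0,1]$ that is supported in a tube, is a positive semidefinite kernel on each fibre, and satisfies $k\geq1-\eps$ on $T_K$.
\end{prop}

\begin{proof}
Take $L$ from Lemma \ref{lem:compact} and $(\eta_n)$ from Lemma \ref{lem:slow}. Let $(\psi_{nj})_j$ be the family that Lemma \ref{lem:compact} provides for $Y_n:=\supp\eta_n\cap s^{-1}(K_0)$. The functions $\zeta_{nj}:=\eta_n\psi_{nj}$ form a locally finite $L$-bounded family. Their sum is at most $1$, and equals $1$ on $s^{-1}(K_0)$. For $(g,h)\in T_K$,
\begin{multline*}
\sum_{n,j}|\zeta_{nj}(g)-\zeta_{nj}(h)|\leq\sum_n|\eta_n(g)-\eta_n(h)|\\
+\sum_n\min\{\eta_n(g),\eta_n(h)\}\sum_j|\psi_{nj}(g)-\psi_{nj}(h)|\leq2\eps,
\end{multline*}
because $g,h\in Y_n$ whenever the minimum is non-zero. Put $k(g,h):=\sum_{n,j}\sqrt{\zeta_{nj}(g)\zeta_{nj}(h)}$. This kernel is continuous, positive semidefinite, bounded by $1$ and supported in $T_L$. On $T_K$ it is at least $\sum_{n,j}\min\{\zeta_{nj}(g),\zeta_{nj}(h)\}\geq1-\eps$.
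\end{proof}

\section{Groupoid Roe algebras, hulls, and amenability at infinity}\label{sec:roe}

\subsection{The Roe algebra}

The following is the construction of \cite[Section 3]{TWY}, applied to $(\sfP,\cale)$.

\begin{defn}
The bounded continuous functions on $\sfP$ that are supported in a tube form a $*$-algebra of integral kernels, which acts on each $L^2(\sfG^x,\lambda^x)$. The \emph{Roe $C^*$-algebra} $C^*_\cale(\sfP)$ is its completion for the supremum over $x$ of the operator norms.
\end{defn}

Sending $f\in C_c(\sfG)$ to the kernel $f(g^{-1}h)$ embeds $C^*_r(\sfG)$ in $C^*_\cale(\sfP)$. For \'etale $\sfG$, the algebra $C^*_\cale(\sfP)$ is the uniform $C^*$-algebra $C^*_u(\sfG)$ of \cite{AD}.

A \emph{$\sfG$-space} is a locally compact Hausdorff space $Z$ with a continuous surjection $\rho:Z\to\sfG_0$ and a continuous left action of $\sfG$. Its transformation groupoid is $Z\rtimes\sfG:=\{(z,\gamma)\mid\rho(z)=r(\gamma)\}$, where $(z,\gamma)$ has range $z$ and source $\gamma^{-1}z$. For $f\in C_c(Z\rtimes\sfG)$ and $z\in Z$, let $\pi_z(f)$ be the operator on $L^2(\sfG^{\rho(z)})$ with kernel
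\[
f_z(g,h):=f(g^{-1}z,g^{-1}h).
\]
The $\pi_z$ are the regular representations, and $\sup_z\|\pi_z(f)\|$ is the norm of $C^*_r(Z\rtimes\sfG)$. The function $f$ is of \emph{positive type} if every $f_z$ is positive semidefinite. A continuous section $\sigma$ of $\rho$ gives a $*$-homomorphism $C^*_r(Z\rtimes\sfG)\to C^*_\cale(\sfP)$, defined by $f\mapsto(f_{\sigma(x)})_x$.

\begin{defn}[\cite{AD}]
The groupoid $\sfG$ is \emph{amenable at infinity} if there is a $\sfG$-space $Z$ with $\rho$ proper and $Z\rtimes\sfG$ amenable. It is \emph{strongly amenable at infinity} if $\rho$ can in addition be chosen to have a continuous section. It is \emph{KW-exact} if the reduced crossed product by $\sfG$ preserves equivariant short exact sequences of $\sfG$-$C^*$-algebras.
\end{defn}

We use four known facts about these notions.
\begin{enumerate}
\item[(F1)] The groupoid $Z\rtimes\sfG$ is amenable if and only if there is a net of functions of positive type in $C_c(Z\rtimes\sfG)$, at most $1$ on the units, that converges to $1$ uniformly on compact sets \cite[Proposition 2.2.13]{ADR}.
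\item[(F2)] If $\sfG$ is amenable at infinity, then it is KW-exact \cite{AD}.
\item[(F3)] If $\sfG$ is KW-exact and $D$ is a separable exact $\sfG$-$C^*$-algebra, then $D\rtimes_r\sfG$ is exact \cite{La}. In particular $C^*_r(Z\rtimes\sfG)$ is exact for every second countable $\sfG$-space $Z$.
\item[(F4)] If $\sfG$ is \'etale and strongly amenable at infinity, then $C^*_u(\sfG)$ is nuclear \cite{AD}.
\end{enumerate}

\subsection{The hull of a family of measures}

We shall need to go the other way, from kernels on the fibres to a $\sfG$-space. Let $\calm$ be the set of pairs $z=(x,(m_i)_{i\geq1})$, where $x\in\sfG_0$ and each $m_i$ is a positive Radon measure on $\sfG\times\sfG$ carried by $\sfG^x\times\sfG^x$. Give $\calm$ the product of the topology of $\sfG_0$ and the vague topologies. Put $\rho(z):=x$, and let $\sfG$ act by left translation of the measures.

Call a subset $Z_0\subseteq\calm$ \emph{controlled} if it is invariant, $\rho(Z_0)=\sfG_0$, and for each $i$ the measures $m_i$ that occur in $Z_0$ are carried by a common tube and have uniformly bounded mass on each compact set. For $\phi\in C_c(\sfG)$ and $p,g$ in the same fibre, write $\phi_p(g):=\phi(p^{-1}g)$. The next lemma is proved in the appendix.

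\begin{lem}\label{lem:hull}
Let $Z$ be the closure of a controlled set $Z_0\subseteq\calm$.
\begin{enumerate}
\item $Z$ is a second countable $\sfG$-space, $\rho:Z\to\sfG_0$ is proper, and $Z_0\rtimes\sfG$ is dense in $Z\rtimes\sfG$.
\item For each $i$ and each real $\phi\in C_c(\sfG)$ there is $\Phi^i\in C_c(Z\rtimes\sfG)$ with
\[
\Phi^i_z(g,h)=\int\phi_p(g)\phi_q(h)\,dm_i(p,q)\qquad\text{for all }z=(x,(m_i))\in Z.
\]
\item Every $f\in C_c(Z\rtimes\sfG)$ satisfies $\|f\|=\sup_{z\in Z_0}\|\pi_z(f)\|$. If $f_z$ is positive semidefinite for all $z\in Z_0$, then $f$ is of positive type.
\end{enumerate}
\end{lem}

We also record a normalization. Given a compact $C\subseteq\sfG_0$, there is a non-negative $u\in C_c(\sfG)$ with $\int u\,d\lambda^y\leq1$ for all $y$, and with equality for $y\in C$. Indeed, take a non-negative $u_0\in C_c(\sfG)$ that is positive on $C$, put $\nu(y):=\int u_0\,d\lambda^y$, and divide $u_0$ by $\max\{\nu\circ r,\min_C\nu\}$.

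\subsection{Amenability at infinity}

\begin{thm}\label{thm:amenable}
If the fibres of $\sfG$ have property A uniformly, then $\sfG$ is strongly amenable at infinity. The $\sfG$-space can be taken second countable.
\end{thm}

\begin{proof}
Let $K_1\subseteq K_2\subseteq\cdots$ be compact sets whose interiors cover $\sfG$. Let $k_i$ be given by Proposition \ref{prop:kernel} for $K_i$ and $1/i$, and put
\[
\sigma(x):=\big(x,(k_i\cdot(\lambda^x\otimes\lambda^x))_i\big)\in\calm .
\]
The map $\sigma$ is continuous, because the kernels $k_i$ and the Haar system are continuous. The set $Z_0:=\sfG\cdot\sigma(\sfG_0)$ is controlled, because $k_i\leq1$ and both the Haar system and the tubes are invariant. Let $Z$ be its closure. Then $\rho$ is proper and has the section $\sigma$, so it remains to verify (F1).

Let $K\subseteq\sfG$ be compact, and let $K^+$ be a compact neighbourhood of $K$. Take $u$ as above for $C=(K^+)_0$, and put $\phi(g):=u(g^{-1})$ and $V:=\supp\phi$. By left invariance,
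\[
\int\phi_p(g)\,d\lambda^{r(g)}(p)=\int u\,d\lambda^{s(g)}\leq1,
\]
with equality if $s(g)\in C$. Let $i$ be so large that $VK^+V^{-1}\subseteq K_i$. Lemma \ref{lem:hull} gives $\Phi^i\in C_c(Z\rtimes\sfG)$ with
\[
\Phi^i_{\sigma(x)}(g,h)=\iint\phi_p(g)\phi_q(h)k_i(p,q)\,d\lambda^x(p)\,d\lambda^x(q).
\]
This kernel is positive semidefinite and takes values in $[0,1]$. Suppose that $g^{-1}h\in K^+$. Then $s(g),s(h)\in C$, and wherever the integrand is non-zero we have
\[
p^{-1}q=(p^{-1}g)(g^{-1}h)(q^{-1}h)^{-1}\in K_i .
\]
Hence $\Phi^i_{\sigma(x)}(g,h)\geq1-1/i$.

These properties pass to all $z\in Z_0$ by translation. By Lemma \ref{lem:hull}, the function $\Phi^i$ is therefore of positive type, takes values in $[0,1]$, and satisfies $\Phi^i(z,\gamma)\geq1-1/i$ whenever $\gamma\in K$. Since $K$ is arbitrary and $i$ can be as large as we like, (F1) applies.
\end{proof}

\section{Exactness and property A}\label{sec:exact}

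\subsection{A comparison estimate}

In this subsection there is no groupoid. We fix an exact $C^*$-algebra $A$ and contractions $a_1,\dots,a_n\in A$. Graphs have no loops or multiple edges, and we use the same letter for a graph and its vertex set. We write $M_F$ for the matrices indexed by a finite set $F$, and $E_{pq}$ for matrix units.

\begin{defn}
A finite graph $F$ is \emph{realized} by $a_1,\dots,a_n$ if there are a representation $\pi$ of $A$ and orthonormal vectors $(e_p)_{p\in F}$ such that each edge has an orientation $(p,q)$ and an index $k$ with $|\langle\pi(a_k)e_q,e_p\rangle|=1$.
\end{defn}

Exactness enters only through the next lemma. What matters is that $N$ does not depend on $F$.

\begin{lem}\label{lem:conn}
For every $\delta>0$ there is an integer $N$ with the following property. For each realized graph $F$ there are a unital completely positive map $\beta:M_N\to M_F$ and contractions $B_{pq}=B_{qp}^*\in M_N$, indexed by the oriented edges, such that
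\[
\operatorname{Re}\beta(B_{pq})_{pq}\geq1-\delta .
\]
\end{lem}

\begin{proof}
Adjoin a unit to $A$, which preserves exactness, and represent the result faithfully and unitally on a Hilbert space $H$. By Kirchberg's theorem the inclusion into $B(H)$ is nuclear \cite[Theorem 3.9.1]{BO}. So there are an integer $N$ and unital completely positive maps $\alpha:A\to M_N$ and $\beta_0:M_N\to B(H)$ with $\|\beta_0\alpha(a_k)-a_k\|\leq\delta$ for all $k$.

Given $F$, extend $\pi$ unitally and define $\theta:A\to M_F$ by $\theta(a)_{pq}:=\langle\pi(a)e_q,e_p\rangle$. This map is unital and completely positive. By Arveson's theorem it has a unital completely positive extension $\tilde\theta$ to $B(H)$. Put $\beta:=\tilde\theta\beta_0$, so that $\|\beta\alpha(a_k)-\theta(a_k)\|\leq\delta$. For each edge choose $(p,q)$ and $k$ such that $\theta(a_k)_{pq}$ has modulus one, and set
\[
B_{pq}:=\overline{\theta(a_k)_{pq}}\;\alpha(a_k),\qquad B_{qp}:=B_{pq}^* .
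\]
The inequality holds for $(p,q)$ by construction. It holds for $(q,p)$ because $\beta$ preserves adjoints.
\end{proof}

For a symmetric matrix $S\in M_F$, let $\|S\|_t$ be the largest norm of a compression of $S$ to a closed ball of radius $t$ in $F$. We now twist $S$ by the connection $B$. The use of high moments to absorb matrix coefficients of bounded size is familiar from the theory of random matrices over exact $C^*$-algebras \cite{HT,Pi}, and the domination of the twisted operator by the scalar one is a discrete form of Kato's inequality.

\begin{prop}\label{prop:compare}
Let $\delta\in(0,1)$ and $N$ be as in Lemma \ref{lem:conn}, and let $F$ be a realized graph. Let $w:F\to(0,\infty)$, and let $c:F\times F\to[0,\infty)$ be symmetric and supported on the edges. Put $S(p,q):=c(p,q)/\sqrt{w(p)w(q)}$. Then for every integer $t\geq1$,
\[
(1-\delta)\sum_{p,q}c(p,q)\leq N^{1/t}\,\|S\|_t\sum_pw(p).
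\]
\end{prop}

\begin{proof}
Scaling $c$ and $w$ by the same factor, we may assume that $\sum_pw(p)=1$. For $Y=\sum_{p,q}Y_{pq}\otimes E_{pq}\in M_N\otimes M_F$ put
\[
\omega(Y):=\sum_{p,q}\sqrt{w(p)w(q)}\;\beta(Y_{pq})_{pq}.
\]
This is the composition of $\beta\otimes\mathrm{id}$ with the vector state of $\sum_p\sqrt{w(p)}\,\delta_p\otimes\delta_p$. Hence $\omega$ is a state.

We claim that
\begin{equation}\label{eq:state}
\omega(Y)\leq N^2\max_p\|Y_{pp}\|\qquad\text{for all }Y\geq0 .
\end{equation}
Let $J:=\sum_{i,j}E_{ij}\otimes\beta(E_{ij})$. The matrix $\sum_{i,j}E_{ij}\otimes E_{ij}$ is $N$ times a projection, and $\mathrm{id}\otimes\beta$ is unital and positive. So $0\leq J\leq N$, and the same holds for the transpose $J^{\top}$. With $W:=1\otimes\operatorname{diag}(\sqrt{w})$, writing out the entries gives $\omega(Y)=\Tr(WYWJ^\top)$. Thus for $Y\geq0$,
\[
\omega(Y)\leq N\Tr(WYW)=N\sum_pw(p)\Tr(Y_{pp}),
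\]
and \eqref{eq:state} follows.

Now consider the self-adjoint operator $T:=\sum_{p,q}S(p,q)\,B_{pq}\otimes E_{pq}$. By Lemma \ref{lem:conn},
\[
\omega(T)=\sum_{p,q}c(p,q)\operatorname{Re}\beta(B_{pq})_{pq}\geq(1-\delta)\sum_{p,q}c(p,q).
\]
The block $(T^{2t})_{pp}$ is a sum over the closed walks of length $2t$ based at $p$. Since the $B_{pq}$ are contractions and $S$ has non-negative entries, its norm is at most $S^{2t}(p,p)$. These walks stay in the ball of radius $t$ about $p$, so $S^{2t}(p,p)\leq\|S\|_t^{2t}$. Jensen's inequality and \eqref{eq:state} now give
\[
\omega(T)^{2t}\leq\omega(T^{2t})\leq N^2\|S\|_t^{2t}.
\]
Taking $2t$-th roots finishes the proof.
\end{proof}

The passage from local norms to a partition of unity is by duality, as in Sako's proof that operator norm localization implies property A \cite{Sa1}.

\begin{thm}\label{thm:criterion}
Let $A$ be an exact $C^*$-algebra, let $a_1,\dots,a_n\in A$ be contractions, and let $\eps\in(0,1)$. There is an integer $t$ such that every finite graph $F$ realized by $a_1,\dots,a_n$ has a finite partition of unity $(\psi_j)$ with the following properties. Each $\psi_j$ is supported in a ball of radius $t$, and $\sum_j|\psi_j(p)-\psi_j(q)|\leq\eps$ for every edge $\{p,q\}$.
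\end{thm}

\begin{proof}
Put $\delta:=\eps^2/24$. Take $N$ from Lemma \ref{lem:conn}, and choose $t\geq1$ with $N^{-1/t}\geq1-\delta$. Let $F$ be realized, with edge set $\mathrm{Ed}$. Call $f:F\to[0,\infty)$ \emph{local} if it is supported in a ball of radius $t$.

Let $\mathcal D\subseteq\R^F\times\R^{\mathrm{Ed}}$ consist of the pairs $(u,v)$ for which there are finitely many local functions $f_j$ with
\[
u_p>\sum_jf_j(p)^2\quad(p\in F),\qquad v_{\{p,q\}}<\sum_jf_j(p)f_j(q)\quad(\{p,q\}\in \mathrm{Ed}).
\]
This is a non-empty open convex cone. We claim that it contains the point $y_0$ given by $u\equiv1$ and $v\equiv1-3\delta$.

If not, there is a non-zero linear functional that is non-negative on $\overline{\mathcal D}$ and non-positive at $y_0$. Write it as $\sum_pw(p)u_p-\sum_{p,q}c(p,q)v_{\{p,q\}}$, with $c$ symmetric and supported on the edges. The cone $\overline{\mathcal D}$ contains $(u,-v)$ for all $u,v\geq0$, so $w\geq0$ and $c\geq0$. Moreover
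\begin{equation}\label{eq:local}
\sum_{p,q}c(p,q)f(p)f(q)\leq\sum_pw(p)f(p)^2\qquad\text{for all local }f,
\end{equation}
and $\sum_pw(p)\leq(1-3\delta)\sum_{p,q}c(p,q)$. In particular $c\neq0$. After adding a small positive constant to $w$, which preserves \eqref{eq:local}, we have $w>0$ and
\[
\sum_pw(p)<(1-\delta)^2\sum_{p,q}c(p,q).
\]
The norm of a symmetric matrix with non-negative entries is the maximum of its quadratic form on non-negative unit vectors. So \eqref{eq:local} says that $\|S\|_t\leq1$, where $S$ is as in Proposition \ref{prop:compare}. That proposition then gives the opposite inequality $(1-\delta)^2\sum c\leq\sum w$. This contradiction proves the claim.

Take local functions $f_j$ that witness $y_0\in\mathcal D$, and add functions supported at single vertices so that $\sum_jf_j^2=1$. Put $\psi_j:=f_j^2$. For an edge $\{p,q\}$, the Cauchy--Schwarz inequality gives
\[
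\sum_j|\psi_j(p)-\psi_j(q)|\leq2\Big(\sum_j|f_j(p)-f_j(q)|^2\Big)^{1/2}\leq2\sqrt{6\delta}=\eps. \qedhere
\]
\end{proof}

\begin{rem}
Take $A=C^*_r(\Gamma)$ with the $a_k$ group elements, or take $A$ to be a uniform Roe algebra with the $a_k$ partial translations. Theorem \ref{thm:criterion} then recovers the implication from exactness to property A in \cite{GK,Oz} and in \cite{Sa2}. Unlike in those settings, $A$ need not contain a group of unitaries or the diagonal operators on $\ell^2(F)$.
\end{rem}

\subsection{The main theorems}

\begin{thm}\label{thm:general}
Let $\sfG$ be a second countable, locally compact, Hausdorff groupoid with a Haar system. The following are equivalent.
\begin{enumerate}
\item $\sfG$ is strongly amenable at infinity.
\item $\sfG$ is amenable at infinity.
\item $\sfG$ is KW-exact.
\item The fibres of $\sfG$ have property A uniformly.
\end{enumerate}
\end{thm}

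\begin{proof}
Clearly (1) implies (2). By (F2), (2) implies (3), and by Theorem \ref{thm:amenable}, (4) implies (1). So assume (3), and fix a non-empty compact set $K\subseteq\sfG$ and $\eps\in(0,1)$.

We first discretize the fibres. Choose a non-negative $\phi\in C_c(\sfG)$ with $\int\phi^2\,d\lambda^y=1$ for $y\in K_0$. Put
\[
V:=\supp\phi,\qquad U:=VV^{-1},\qquad K':=U\cup U(K\cup K^{-1})U .
\]
The sets $U$ and $K'$ are compact and symmetric, and they contain $K_0$. Call a finite set $F\subseteq\sfG^x\cap s^{-1}(K_0)$ \emph{separated} if the sets $pV$ with $p\in F$ are pairwise disjoint. In that case the functions $\phi_p$ are orthonormal in $L^2(\sfG^x)$. Each $pV$ has measure at least $\|\phi\|_\infty^{-2}$, so a separated set has at most
\[
n(B):=\Big\lceil\|\phi\|_\infty^2\sup_y\lambda^y(BV)\Big\rceil
\]
points in a compact set $B$.

Make a separated set $F$ into a graph by joining distinct points $p,q$ when $p^{-1}q\in K'$. Left translates of separated sets are separated, so all degrees are at most $D:=n(K')$. By greedy colouring, the edges of $F$ split into $2D$ matchings, some of which may be empty.

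Next we realize all these graphs in one exact algebra. Let $Z_0\subseteq\calm$ consist of the points $(x,(m_i))$ of the following form. For $i>2D$ we have $m_i=0$. For $i\leq2D$ we have $m_i=\sum\delta_{(p,q)}$, the sum running over the edges of a matching in some separated subset of $\sfG^x$, with one orientation chosen for each edge. Empty matchings are allowed. The set $Z_0$ is invariant, its measures are carried by $T_{K'}$, and $m_i(B\times B)\leq n(B)$. So $Z_0$ is controlled. Let $Z$ be its closure. By (F3) the algebra $A:=C^*_r(Z\rtimes\sfG)$ is exact.

Let $\Phi^1,\dots,\Phi^{2D}\in A$ be given by Lemma \ref{lem:hull} for our function $\phi$. For $z\in Z_0$,
\[
\pi_z(\Phi^i)=\sum_{(p,q)\in\supp m_i}\langle\,\cdot\,,\phi_q\rangle\,\phi_p
\]
is a partial isometry. So the $\Phi^i$ are contractions, by Lemma \ref{lem:hull}(3). Given a separated set $F$, split its edges into $2D$ matchings and let $z\in Z_0$ be the corresponding point. The representation $\pi_z$ and the vectors $(\phi_p)_{p\in F}$ show that $F$ is realized by $\Phi^1,\dots,\Phi^{2D}$. Let $t$ be given by Theorem \ref{thm:criterion} for these elements and $\eps$.

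Finally, let $F\subseteq\sfG^x\cap s^{-1}(K_0)$ be any finite set, and let $F'$ be a maximal separated subset of $F$. For each $p\in F$ there is $p'\in F'$ with $pV\cap p'V\neq\varnothing$, and so $p'^{-1}p\in U$. If $p^{-1}q\in K$, then $p'^{-1}q'\in UKU$, so $p'$ and $q'$ are equal or adjacent. Pull back the partition of unity of $F'$ along $p\mapsto p'$. The result is $(K,\eps)$-slow on $F$. It is $L$-bounded for $L:=U(K')^{2t}U$, which depends on neither $x$ nor $F$. This proves (4).
\end{proof}

In the \'etale case the required contractions already lie in $C^*_r(\sfG)$. Recall that a twist $\Sigma$ over $\sfG$ determines a Fell line bundle, and that $C^*_r(\sfG,\Sigma)$ is the reduced completion of its compactly supported continuous sections \cite{Re}.

\begin{thm}\label{thm:etale}
Let $\sfG$ be a second countable, locally compact, Hausdorff, \'etale groupoid. Conditions (1)--(4) of Theorem \ref{thm:general} are equivalent to each of the following.
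\begin{enumerate}\setcounter{enumi}{4}
\item The Roe algebra $C^*_\cale(\sfP)=C^*_u(\sfG)$ is nuclear.
\item $C^*_r(\sfG)$ is exact.
\item $C^*_r(\sfG,\Sigma)$ is exact for some twist $\Sigma$.
\item $C^*_r(\sfG,\Sigma)$ is exact for every twist $\Sigma$.
\end{enumerate}
\end{thm}

\begin{proof}
By (F4), (1) implies (5). Since $C^*_r(\sfG)\subseteq C^*_\cale(\sfP)$, (5) implies (6). Each of (6) and (8) implies (7), by taking the trivial twist.

Assume (4), and let $Z$ be the space from Theorem \ref{thm:amenable}. As $\rho$ is proper and surjective, pulling back sections embeds $C^*_r(\sfG,\Sigma)$ in $C^*_r(Z\rtimes\sfG,\rho^*\Sigma)$. The reduced $C^*$-algebra of a twist over an amenable \'etale groupoid is nuclear \cite{Ta}. So (8) holds.

It remains to show that (7) implies (4). Fix a compact set $K$ and $\eps\in(0,1)$, and put $K':=K\cup K^{-1}\cup K_0$. Cover $K'$ by finitely many open bisections over which the line bundle is trivial. We obtain sections $a_1,\dots,a_n$, each compactly supported in a bisection, such that $|a_k|\leq1$ and the sets $\{|a_k|=1\}$ cover $K'$. The norm of a section supported in a bisection is its supremum norm, so the $a_k$ are contractions in $C^*_r(\sfG,\Sigma)$.

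The regular representation $\pi_x$ at a unit $x$ has an orthonormal basis $(e_p)_{p\in\sfG^x}$, where $e_p$ is a unit vector in the line over $p^{-1}$. In this basis
\[
|\langle\pi_x(a)e_q,e_p\rangle|=|a(p^{-1}q)| .
\]
Make a finite set $F\subseteq\sfG^x\cap s^{-1}(K_0)$ into a graph by joining distinct points $p,q$ when $p^{-1}q\in K'$. By the last formula, $F$ is realized by $a_1,\dots,a_n$. Theorem \ref{thm:criterion} gives an integer $t$, independent of $x$ and $F$, and a $(K')^{2t}$-bounded family that is $(K,\eps)$-slow on $F$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{\'Etale groupoids and Cartan subalgebras}

Several known results assume KW-exactness or strong amenability at infinity. By Theorem \ref{thm:etale} these hypotheses can be read off from the $C^*$-algebra.

\begin{cor}\label{cor:etale}
Let $\sfG$ be a second countable, locally compact, Hausdorff, \'etale groupoid such that $C^*_r(\sfG)$ is exact.
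\begin{enumerate}
\item $\sfG$ is inner exact. That is, for every closed invariant set $Y\subseteq\sfG_0$ the sequence
\[
0\to C^*_r(\sfG|_{\sfG_0\setminus Y})\to C^*_r(\sfG)\to C^*_r(\sfG|_Y)\to0
\]
is exact.
\item If the canonical map $C^*(\sfG)\to C^*_r(\sfG)$ is injective, then $\sfG$ is amenable.
\item The Baum--Connes assembly map for $\sfG$ is split injective.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is KW-exactness applied to the ideal $C_0(\sfG_0\setminus Y)$ of $C_0(\sfG_0)$. For \'etale groupoids that are strongly amenable at infinity, (2) is a theorem of Kranz \cite{Kr} and (3) is a theorem of B\"onicke and Proietti \cite{BP}.
\end{proof}

\begin{cor}
A separable $C^*$-algebra with a Cartan subalgebra is exact if and only if the associated Weyl groupoid is amenable at infinity.
\end{cor}

\begin{proof}
By Renault's theorem \cite{Re}, the algebra is $C^*_r(\sfG,\Sigma)$ for a twist $\Sigma$ over the Weyl groupoid $\sfG$, which is second countable, Hausdorff and \'etale. Now apply Theorem \ref{thm:etale}.
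\end{proof}

\subsection{Foliations}

\begin{cor}\label{cor:fol}
Let $\calf$ be a regular foliation of a closed manifold $M$ whose holonomy groupoid $\sfG$ is Hausdorff. The following are equivalent:
\begin{enumerate}
\item the foliation $C^*$-algebra $C^*_r(\sfG)$ is exact;
\item the holonomy covers of the leaves have property A uniformly, in the sense of Example \ref{ex:fol};
\item $\sfG$ is strongly amenable at infinity.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{thm:general} and (F3), conditions (2) and (3) are equivalent and imply (1). Assume (1). Let $Q\subseteq M$ be an embedded transversal that meets every leaf. The restriction $\sfG|_Q$ is \'etale and equivalent to $\sfG$, so the two reduced $C^*$-algebras are Morita equivalent \cite{SW}. Hence $C^*_r(\sfG|_Q)$ is exact, and by Theorem \ref{thm:etale} the fibres of $\sfG|_Q$ have property A uniformly.

The map $r:s^{-1}(Q)\to M$ is open and surjective, and $M$ is compact. So there is a compact $B\subseteq s^{-1}(Q)$ with $r(B)=M$. Given a compact $K\subseteq\sfG$ and $\eps>0$, apply Definition \ref{def:A} in $\sfG|_Q$ to the compact set $B^{-1}KB\cup s(B)$, and call the resulting compact set $L'$.

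Let $F\subseteq\sfG^x$ be finite. After a left translation we may assume that $x\in Q$. For $p\in F$ choose $b_p\in B$ with $r(b_p)=s(p)$. The map $p\mapsto pb_p$ takes $F$ into a fibre of $\sfG|_Q$. Pulling back along it gives a $BL'B^{-1}$-bounded family that is $(K,\eps)$-slow on $F$.
\end{proof}

\section{Appendix}

We prove Lemma \ref{lem:hull}. The argument is of a standard kind, and is included to make the article self-contained.

\begin{proof}[Proof of Lemma \ref{lem:hull}]
The positive Radon measures on $\sfG\times\sfG$ form a separable metrizable space in the vague topology. A set of them is relatively compact if its masses are bounded on each compact set. The space $\calm$ is closed in the product of $\sfG_0$ with countably many copies of this space. Indeed, a compact set that misses $\sfG^x\times\sfG^x$ also misses $\sfG^y\times\sfG^y$ for all $y$ near $x$. It follows that $Z$ is second countable and that $\rho:Z\to\sfG_0$ is proper. In particular $Z$ is locally compact.

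Suppose that $\gamma_n\to\gamma$ in $\sfG$, that $m^{(n)}\to m$ vaguely, and that $v\in C_c(\sfG\times\sfG\times\sfG)$. Then
\begin{equation}\label{eq:cont}
\int v(\gamma_n,p,q)\,dm^{(n)}(p,q)\longrightarrow\int v(\gamma,p,q)\,dm(p,q),
\end{equation}
because the integrands converge uniformly and are supported in a fixed compact set, on which the masses are bounded. For $f\in C_c(\sfG\times\sfG)$, consider the two functions
\[
(\gamma,p,q)\mapsto f(\gamma p,\gamma q),\qquad(\gamma,p,q)\mapsto\phi(p^{-1})\phi(q^{-1}\gamma).
\]
Each is defined and continuous on a closed subset of $\sfG\times\sfG\times\sfG$, and becomes compactly supported when multiplied by a cutoff function in $\gamma$. By Tietze's theorem, \eqref{eq:cont} applies to both.

The first function shows that the action on $\calm$ is continuous. As $r$ and $s$ are open, the following holds. If $z_n\in Z_0$ converges to $z$ and $\gamma$ is an arrow with range, or source, $\rho(z)$, then along a subsequence there are arrows $\gamma_n\to\gamma$ with range, or source, $\rho(z_n)$. Hence $Z$ is invariant and $Z_0\rtimes\sfG$ is dense in $Z\rtimes\sfG$. This proves (1).

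The second function shows that
\[
\Phi^i(z,\gamma):=\int\phi(p^{-1})\phi(q^{-1}\gamma)\,dm_i(p,q)
\]
is continuous on $Z\rtimes\sfG$. Substituting $(g^{-1}z,g^{-1}h)$ gives the formula in (2). Let $V:=\supp\phi$, and let $L$ be a compact set such that $T_L$ carries the measures $m_i$ of $Z_0$. As $T_L$ is closed, it also carries those of $Z$. So $\Phi^i(z,\gamma)=0$ unless $\gamma\in V^{-1}LV$. Since $\rho$ is proper, $\Phi^i$ has compact support. This proves (2).

For $\xi,\eta\in C_c(\sfG)$, the quantities $\langle\pi_z(f)\xi,\eta\rangle$ and $\|\xi\|_{L^2(\sfG^{\rho(z)})}$ depend continuously on $z$. The restrictions of such functions are dense in each $L^2(\sfG^x)$. So a bound on $\|\pi_z(f)\|$ extends from $Z_0$ to $Z$. Finally, let $z\in Z$ and $g_1,\dots,g_n\in\sfG^{\rho(z)}$. Approximating $z$ from $Z_0$, and the $g_a$ as above, exhibits the matrix $[f_z(g_a,g_b)]$ as a limit of matrices of the same form at points of $Z_0$. This proves (3).
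\end{proof}

\end{document}
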